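# Sharp truncation: a counterexample to Müller's problem and a theorem for all constant rank operators

Claude

*Autonomous unpublished manuscript*

**Abstract.** Müller proved that a sequence of gradients approaching a compact convex set in $L^1$ can be changed on small sets so that it approaches the set in $L^\infty$. He asked whether convexity can be replaced by quasiconvexity. We show that it cannot, even for polyconvex sets of $6\times2$ matrices. The same example gives a continuous extended-valued quasiconvex integrand whose integral is not weakly lower semicontinuous. For convex sets, we extend Müller's theorem to every differential constraint of constant rank. This includes the $\mathcal A$-free truncation conjectured by Behn, Gmeineder and Schiffer.

## 1. Introduction

Refining a lemma of Zhang [15], Müller [10] proved the following. Let $K\subset\mathbb R^{m\times n}$ be compact and convex, and let $u_j\in W^{1,1}_{\rm loc}(\mathbb R^n;\mathbb R^m)$ satisfy $\int\operatorname{dist}(Du_j,K)\to0$. Then there are Lipschitz maps $v_j$ with
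$$\|\operatorname{dist}(Dv_j,K)\|_\infty\to0,\qquad |\{u_j\ne v_j\}|\to0.\tag{1}$$
We settle two questions about the scope of this theorem.

### 1.1 Quasiconvex sets

Müller [10] posed the problem of whether (1) holds for all compact *quasiconvex* sets, that is, compact zero sets of nonnegative finite quasiconvex functions. To my knowledge it has remained open. The answer is negative.

Identify $\mathbb R^{6\times2}$ with $\mathbb C^{3\times2}$, use the Frobenius norm, and put
$$\Sigma=\left\{\begin{pmatrix}a&0\\0&b\\ab&ab\end{pmatrix}:|a|=|b|=1\right\},\qquad K_*=\Sigma\cup\{0\}.$$
Then $|F|=2$ on $\Sigma$. For $m\ge6$ and $n\ge2$, regard these sets as subsets of $\mathbb R^{m\times n}$ by adding zero entries. The torus $\Sigma$ is Šverák's example of a non-compact differential inclusion [14]; see also [6]. The set and its algebraic properties are not new. The new fact is the following dichotomy.

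**Theorem A.** *Let $m\ge6$ and $n\ge2$. There is $\varepsilon_0\in(0,\frac14]$ with the following property. If $U\subset\mathbb R^n$ is open and connected, and $v\in W^{1,1}_{\rm loc}(U;\mathbb R^m)$ satisfies $\operatorname{dist}(Dv,K_*)\le\varepsilon_0$ a.e., then either $|Dv|\le\varepsilon_0$ a.e. or $\operatorname{dist}(Dv,\Sigma)\le\varepsilon_0$ a.e.*

**Corollary B.** *The set $K_*$ is compact and polyconvex, hence quasiconvex. There are uniformly Lipschitz maps $u_j\in C_c^\infty(\mathbb R^n;\mathbb R^m)$ with $\int\operatorname{dist}(Du_j,K_*)\to0$ such that*
$$|\{|Du_j-Dv|\ge1\}|\ge|B_{1/2}|$$
*for every $j$ and every Lipschitz $v$ with $\|\operatorname{dist}(Dv,K_*)\|_\infty\le\varepsilon_0$. In particular, (1) is impossible.*

Following Ball and Murat [2], a Borel function $W:\mathbb R^{m\times n}\to[0,\infty]$ is *$W^{1,p}$-quasiconvex* if
$$|D|\,W(F)\le\int_DW(F+D\phi)$$
for all $F$, all bounded open $D$ with $|\partial D|=0$, and all $\phi\in W_0^{1,p}(D;\mathbb R^m)$. This condition is necessary for weak lower semicontinuity. A discontinuous example shows that it is not sufficient [2, Example 3.5], and the stronger notion of closed quasiconvexity is used instead [1, 9]. The question whether it suffices for *continuous* integrands goes back to [2, §3]. Theorem A answers this too.

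**Corollary C.** *For $m\ge6$ and $n\ge2$ there is a continuous $W:\mathbb R^{m\times n}\to[0,\infty]$, smooth where it is finite, which is $W^{1,p}$-quasiconvex for all $1\le p\le\infty$, but for which $u\mapsto\int_{B_1}W(Du)$ is not sequentially weak-$*$ lower semicontinuous on $W^{1,\infty}$. Hence it is not sequentially weakly lower semicontinuous on any $W^{1,p}$, $p<\infty$.*

These counterexamples do not decide the case $m\le5$, and the integrand in Corollary C takes the value $+\infty$.

### 1.2 General differential constraints

Let $\mathcal A=\sum_{|\alpha|=\ell}A_\alpha\partial^\alpha\neq0$, where $\ell\ge1$ and the $A_\alpha:V\to Y$ are linear maps between Euclidean spaces. The operator has *constant rank* if the rank of $A(\xi)=\sum A_\alpha\xi^\alpha$ is the same for all $\xi\in\mathbb R^n\setminus\{0\}$.

The closest previous results are these.

* Schiffer [12] proved an $L^1$–$L^\infty$ truncation for closed differential forms.
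* Behn, Gmeineder and Schiffer [3] proved one for divergence-free symmetric $3\times3$ fields. They conjectured an extension to operators of constant rank over $\mathbb C$.
* Gallenmüller [5] proved the sharp form (1) with $\mathcal Au_j$ in place of $Du_j$. He does not need constant rank, but he needs $\ell\le2$ and $\sup_j\|D^\ell u_j\|_\infty<\infty$.

The first two results lose a constant factor in the $L^\infty$ bound, as Zhang's lemma does.

**Theorem D.** *Let $\mathcal A$ have constant rank and let $0<\varepsilon\le1$. There is $C=C(\mathcal A,\varepsilon)$ with the following property. Let $X=\mathbb R^n$ or $\mathbb T^n$. Let $f\in L^1_{\rm loc}(X)$ take values in $V$ or $Y$, let $K$ be a nonempty compact convex subset of that space, and let $\lambda>0$. Put $d=\operatorname{dist}(f,K)$ and assume that $I:=\int_{\{d>\lambda\}}d<\infty$.*

*(i) If $\mathcal Af=0$, there is $g$ with $\mathcal Ag=0$ and*
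$$\|\operatorname{dist}(g,K)\|_\infty\le\varepsilon\operatorname{diam}K+C\lambda,\tag{2}$$
$$|\{f\ne g\}|\le\frac{CI}\lambda,\qquad \|f-g\|_1\le C\Big(1+\frac{\operatorname{diam}K}\lambda\Big)I.\tag{3}$$

*(ii) If $X=\mathbb R^n$ and $f=\mathcal Au$ with $u\in L^1_{\rm loc}$, there is $v\in L^1_{\rm loc}$ such that $g=\mathcal Av$ satisfies (2) and (3), and $|\{u\ne v\}|\le CI/\lambda$.*

For $K=\{0\}$, part (i) gives all four conclusions of [3, Theorem 1.2]. It therefore proves the conjectured truncation, under the weaker hypothesis of constant rank over $\mathbb R$. In that case the two norm bounds alone are a $K$-closedness statement of the kind studied in [4, 7]. Theorem D also controls the set on which $f$ is changed, and allows $\varepsilon\to0$.

**Corollary E.** *Let $\mathcal A$ have constant rank and let $K$ be nonempty, compact and convex. If $\mathcal Af_j=0$ and $\int_X\operatorname{dist}(f_j,K)\to0$, then there are $g_j$ with $\mathcal Ag_j=0$ and*
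$$\|\operatorname{dist}(g_j,K)\|_\infty+|\{f_j\ne g_j\}|+\|f_j-g_j\|_1\to0.$$
*Likewise, (1) holds on $\mathbb R^n$ with $\mathcal A$ in place of $D$ and with $u_j,v_j\in L^1_{\rm loc}$.*

### 1.3 Method

Theorem D was prompted by a loose analogy with a Calderón–Zygmund-type construction of Stopar [13] for quasi-copulas. He stops at the scale where an average crosses a threshold and averages the mass at that scale. This preserves the marginal constraints and changes nothing elsewhere. He then telescopes the resulting approximations.

Both proofs below average at a stopping scale. For Theorem D we telescope across scales and localize each increment through a potential, which preserves the constraint. For Theorem A we average a hypothetical truncation at its stopping scale $\rho(x)$. The phases of these averages form a map with derivative close to $\rho^{-1}\mathrm{Id}$. At a transition from $\Sigma$ to $0$ the scale $\rho$ would have to vanish, and we show that no such map allows this.

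## 2. The set $K_*$

For $F\in\mathbb C^{3\times2}$ with rows $F_1,F_2,F_3$, let $N(F)$ be the vector with entries
$$F_{12},\quad F_{21},\quad F_{31}-F_{32},$$
$$F_{31}-\det(F_1,F_2),\quad F_{11}-\det(F_3,\overline{F_2}),\quad F_{22}-\det(\overline{F_1},F_3).$$
In larger dimensions, append all the additional entries of $F$ to $N(F)$. The real and imaginary parts of $N$ are linear combinations of minors.

**Lemma 1.** $K_*=N^{-1}(0)$.

*Proof.* The first three entries vanish exactly when the rows are $(a,0)$, $(0,b)$, $(c,c)$. The other equations then read $c=ab$, $a=c\bar b$, $b=\bar ac$. If one of $a,b,c$ vanishes, all do. Otherwise the equations are equivalent to $c=ab$ and $|a|=|b|=1$. ∎

Fix a smooth convex nondecreasing $\beta:\mathbb R\to[0,\infty)$ with zero set $(-\infty,4]$. Then
$$q(F)=|N(F)|^2+\beta(|F|^2)\tag{4}$$
is smooth, polyconvex and coercive, and its zero set is $K_*$. Thus $K_*$ is polyconvex.

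**Lemma 2.** *Let $v:\mathbb R^2\to\mathbb C^3$ be Lipschitz with $Dv\in K_*$ a.e., and put $z_k=\partial_kv_k$ for $k=1,2$. Then either $z_1=z_2=0$, or $z_k=a_ke^{itx_k}$ with $|a_k|=1$ and a common $t\in\mathbb R$.*

*Proof.* Since $\partial_2v_1=\partial_1v_2=0$, the function $z_k$ depends only on $x_k$. The identity $|z_1(x_1)|=|z_2(x_2)|\in\{0,1\}$ shows that both moduli are the same constant. Suppose that it is $1$.

From $\partial_1v_3=\partial_2v_3=z_1z_2$ we get $z_1'\otimes z_2=z_1\otimes z_2'$ in distributions. Test in $x_2$ against a function $\eta\in C_c^\infty$ with $\int z_2\eta=1$. This gives $z_1'=cz_1$ for a constant $c$, and then $z_2'=cz_2$. Since $|z_k|=1$, the constant $c$ is purely imaginary. ∎

## 3. Proof of Theorem A

Until the last step we take $(m,n)=(6,2)$. For $v:U\to\mathbb C^3$ with bounded gradient and $k=1,2$, define
$$z_k=\mathbf 1_U\,\partial_kv_k,\qquad Z_k(x,r)=\frac1{2\pi r^2}\int_{\mathbb R^2}e^{-|x-y|^2/(2r^2)}z_k(y)\,dy.$$
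These averages are smooth on $\mathbb R^2\times(0,\infty)$. Our threshold is $\theta=e^{-1/2}\in(\frac14,\frac34)$.

**Lemma 3.** *There is $\varepsilon_0\in(0,\frac14]$ with the following property. Suppose that $\operatorname{dist}(Dv,K_*)\le\varepsilon_0$ a.e. in $U$, that $B(x,r/\varepsilon_0)\subset U$, and that $|Z_1(x,r)|=\theta$. Then $Z_2(x,r)\ne0$, and there is $\sigma\in\{\pm1\}$ such that, at $(x,r)$,*
$$\left|\frac{r\nabla_xZ_k}{Z_k}-i\sigma e_k\right|\le\frac1{10},\qquad \left|\frac{r\,\partial_rZ_k}{Z_k}+1\right|\le\frac1{10}\qquad(k=1,2).\tag{5}$$

*Proof.* The statement is invariant under $v\mapsto r^{-1}v(x+r\,\cdot)$ and under adding constants. If it fails, there are counterexamples $v^j$ with $\varepsilon_0=1/j$, $(x,r)=(0,1)$ and $v^j(0)=0$. Their domains contain $B(0,j)$.

A subsequence converges weakly-$*$ in $W^{1,\infty}$ on every ball to a Lipschitz map $v$ on $\mathbb R^2$. Minors are weak-$*$ continuous and $N(Dv^j)\to0$ uniformly. By Lemma 1, $Dv\in K_*$ a.e.

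The functions $z_k^j$ are uniformly bounded, so they converge weakly-$*$ in $L^\infty(\mathbb R^2)$ to $z_k$. The values of $Z_k^j$ and its first derivatives at $(0,1)$ are integrals against fixed $L^1$ kernels. They therefore converge to the corresponding values for $v$. In particular $|Z_1(0,1)|=\theta$, so Lemma 2 gives
$$Z_k(x,r)=a_ke^{itx_k-t^2r^2/2}\quad\text{with } t=\pm1.$$
For this limit, $Z_2(0,1)\neq0$ and the left sides of (5) vanish at $(0,1)$ with $\sigma=t$. So the conclusion holds for large $j$, a contradiction. ∎

The next lemma uses a triangle argument familiar from the theory of $\delta$-monotone maps; compare [8].

**Lemma 4.** *Let $B\subset\mathbb R^2$ be an open disc and $y\in\partial B$. Suppose that $0<\rho(x)\le|x-y|$ on $B$. Then no $\Phi\in C^1(B;\mathbb R^2)$ satisfies $|\rho D\Phi-\mathrm{Id}|\le\frac14$ throughout $B$.*

*Proof.* Suppose that $\Phi$ does. Choose $a,b\in B$ so that $a,b,y$ form an equilateral triangle, and put $e=(b-a)/|b-a|$. For every unit vector $\tau$ with $e\cdot\tau\ge\frac12$,
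$$\partial_\tau(e\cdot\Phi)(x)\ge\frac1{4\rho(x)}\ge\frac1{4|x-y|}.$$
Let $c$ lie on the open segment from $(a+b)/2$ to $y$. The segments from $a$ to $c$ and from $c$ to $b$ lie in $B$, and both directions satisfy $e\cdot\tau\ge\frac12$. Integrate along them and discard the positive contribution of the second:
$$e\cdot(\Phi(b)-\Phi(a))\ge\frac14\int_0^{|a-c|}\frac{ds}{s+|c-y|}=\frac14\log\Big(1+\frac{|a-c|}{|c-y|}\Big).$$
The left side is fixed, and the right side tends to infinity as $c\to y$. ∎

*Proof of Theorem A.* Take $\varepsilon_0$ from Lemma 3. Since $U$ is connected, it suffices to prove the dichotomy in each open disc $D$ with $\overline D\subset U$. Choose $r_0>0$ such that $B(x,r_0/\varepsilon_0)\subset U$ for all $x\in D$. Put $h=|Z_1|$ on $D\times(0,r_0)$.

**Step 1: the threshold is crossed at most once.** Wherever $h=\theta$, (5) gives $r\partial_r\log h\le-\frac9{10}$. Consequently
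$$h(x,r)\le\theta\quad\Longrightarrow\quad h(x,s)<\theta\ \text{ for all }s\in(r,r_0).\tag{6}$$
Indeed, $h(x,\cdot)<\theta$ immediately to the right of $r$, and at a first return to $\theta$ its derivative would be nonnegative.

Define the open set
$$G=\{x\in D: h(x,r)>\theta\text{ for some }r\in(0,r_0)\}.$$
By (6), if $x\in G$ then $h(x,r)>\theta$ for all small $r$. If $x\in D\setminus G$ then $h(x,r)<\theta$ for all $r\in(0,r_0)$.

For a.e. $x$ we have $h(x,r)\to|z_1(x)|$ as $r\to0$. Also, $|z_1|\le\frac14$ where $|Dv|\le\varepsilon_0$, and $|z_1|\ge\frac34$ where $\operatorname{dist}(Dv,\Sigma)\le\varepsilon_0$. Hence $Dv$ is $\varepsilon_0$-close to $\Sigma$ a.e. in $G$, and to $0$ a.e. in $D\setminus G$. It remains to show that $G=\emptyset$ or $G=D$.

**Step 2: the stopping scale.** Suppose otherwise. Take a point of $G$ very close to a point of $D\cap\partial G$, and take the largest open disc in $G$ with that centre. This gives a disc $B\subset G$ and a point $y\in\partial B\cap(D\setminus G)$.

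Since $h(y,r_0/2)<\theta$, we may shrink $B$, keeping $y$ on its boundary, so that $h(\cdot,r_0/2)<\theta$ on $B$. By Step 1, each $x\in B$ has a unique $\rho(x)\in(0,r_0/2)$ with
$$h(x,\rho(x))=\theta.$$
By the implicit function theorem, $\rho$ is smooth, and (5) gives
$$|\nabla\rho|=\frac{|\operatorname{Re}(\nabla_xZ_1/Z_1)|}{|\operatorname{Re}(\partial_rZ_1/Z_1)|}\le\frac19.$$
For each $r\in(0,r_0)$ we have $h(y,r)<\theta$, so $\rho(x)<r$ for $x\in B$ near $y$. Thus $\rho(x)\to0$ as $x\to y$. Since $B$ is convex, $\rho(x)\le|x-y|$ on $B$.

**Step 3: the phases.** By Lemma 3, the smooth functions $x\mapsto Z_k(x,\rho(x))$ do not vanish on $B$. They therefore have smooth arguments $\Phi_k:B\to\mathbb R$, and
$$\rho\nabla\Phi_k=\operatorname{Im}\frac{\rho\nabla_xZ_k}{Z_k}+\Big(\operatorname{Im}\frac{\rho\,\partial_rZ_k}{Z_k}\Big)\nabla\rho.$$
By (5),
$$|\rho\nabla\Phi_k-\sigma(x)e_k|\le\tfrac1{10}+\tfrac1{90}=\tfrac19\qquad(k=1,2).$$
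In particular, $\sigma(x)$ is the sign of the continuous nonvanishing function $\partial_1\Phi_1$, so it is constant. The map $\Phi=\sigma(\Phi_1,\Phi_2)$ satisfies $|\rho D\Phi-\mathrm{Id}|\le\sqrt2/9<\frac14$. This contradicts Lemma 4 and proves the planar case.

**Step 4: higher dimensions.** Halve the planar constant $\varepsilon_0$, work in a ball in $U$, and let $\chi=\mathbf 1_{\{|Dv|>1\}}$. Let $a=e_1$, or $a=e_1+e_k$ with $3\le k\le n$. Restrict the first six real components of $v$ to the planes $(s,t)\mapsto x+sa+te_2$.

If $F\in K_*$ and $|Dv-F|\le\varepsilon_0$, then the first six rows of $(Dv\,a\mid Dv\,e_2)$ are within $\sqrt2\,\varepsilon_0$ of the $6\times2$ block of $F$. By the planar case and Fubini's theorem, $\chi$ is a.e. constant on almost every such slice of the ball. So its distributional derivatives in the directions $e_1$, $e_2$ and $e_1+e_k$ vanish. Hence $\chi$ is constant. ∎

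## 4. Proofs of Corollaries B and C

The bounded map
$$w(x)=-i\big(e^{ix_1},e^{ix_2},e^{i(x_1+x_2)}\big),$$
with any further components equal to zero, satisfies $Dw\in\Sigma$ everywhere.

*Proof of Corollary B.* For $j\ge2$ choose $\zeta_j\in C_c^\infty(B_1;[0,1])$ with $\zeta_j=1$ on $B_{1-1/j}$ and $|\nabla\zeta_j|\le2j$. Put $u_j(x)=j^{-1}\zeta_j(x)w(jx)$. The gradients $Du_j$ are uniformly bounded, lie in $\Sigma$ on $B_{1-1/j}$, and vanish outside $B_1$. Thus $\int\operatorname{dist}(Du_j,K_*)=O(1/j)$.

Apply Theorem A to $v$. In the first alternative, $|Du_j-Dv|\ge1$ a.e. on $B_{1/2}$. In the second, this holds a.e. outside $B_1$. Since $Du_j=Dv$ a.e. on $\{u_j=v\}$, (1) fails. ∎

The same sequence is a counterexample for the polyconvex sets $\{q\le\delta\}$ with $\delta>0$ small. These sets have nonempty interior.

*Proof of Corollary C.* With $q$ as in (4), choose $\delta>0$ so that $q(F)\le\delta$ implies $\operatorname{dist}(F,K_*)\le\varepsilon_0$. Let $\omega(s)=s/(\delta-s)$ for $0\le s<\delta$, and $\omega(s)=\infty$ for $s\ge\delta$. Define
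$$W(F)=\omega(q(F))+\mathbf 1_{\{|F|<1\}}.$$
Since $W=\infty$ near the sphere $|F|=1$, the function $W$ is continuous into $[0,\infty]$ and smooth where finite.

Let $\phi\in W_0^{1,1}(D;\mathbb R^m)$ satisfy $\int_DW(F+D\phi)<\infty$. Then $q(F+D\phi)<\delta$ a.e. in $D$, so the zero extension of $\phi$ is Lipschitz. Minors are null Lagrangians, and $\omega$ is convex and nondecreasing. Jensen's inequality therefore gives
$$|D|\,\omega(q(F))\le\int_D\omega(q(F+D\phi))<\infty.\tag{7}$$
In particular $q(F)<\delta$. Theorem A now applies to $Fx+\phi(x)$ on all of $\mathbb R^n$, and yields
$$\mathbf 1_{\{|F+D\phi|<1\}}=\mathbf 1_{\{|F|<1\}}\quad\text{a.e.}$$
Integrating this over $D$ and adding (7) proves $W^{1,1}$-quasiconvexity, and hence $W^{1,p}$-quasiconvexity for every $p$.

Finally, $w_j(x)=j^{-1}w(jx)$ converges weakly-$*$ to $0$ in $W^{1,\infty}$. We have $W(Dw_j)=0$ everywhere, whereas $W(0)=1$. ∎

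## 5. Proof of Theorem D

We regard functions on $\mathbb T^n$ as periodic functions on $\mathbb R^n$. We use $\hat\kappa(\xi)=\int e^{-ix\cdot\xi}\kappa(x)\,dx$, and write $\kappa_k(x)=2^{kn}\kappa(2^kx)$ for a kernel $\kappa$. Let $M$ be the Hardy–Littlewood maximal operator. For a Schwartz kernel $\kappa$ and a function $d\ge0$,
$$(|\kappa_k|*d)(x)\le C(\kappa,R)\,Md(y)\qquad\text{if }|x-y|\le R2^{-k}.\tag{8}$$
This follows from the bound $|\kappa_k(x-z)|\le C2^{kn}(1+2^k|y-z|)^{-n-1}$.

### 5.1 An almost positive kernel

We need a real even Schwartz function $\varphi$ with
$$\hat\varphi\in C_c^\infty,\qquad\hat\varphi=1\text{ near }0,\qquad\|\varphi\|_1\le1+\varepsilon.$$
Take real even Schwartz functions $a$ and $c$ with compactly supported Fourier transforms, such that $a\ge0$, $\int a=1$, and $\hat c=1$ near $0$. Put $c^t=t^nc(t\,\cdot)$ and $\varphi=a+c^t-a*c^t$. Then $1-\hat\varphi=(1-\hat a)(1-\widehat{c^t})$ vanishes near $0$. Moreover,
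$$\|c^t-a*c^t\|_1\le\int a(y)\,\|c-c(\cdot-ty)\|_1\,dy\to0\qquad(t\to0).$$
So a small $t$ works.

Put $S_kf=\varphi_k*f$ and $\Delta_k=S_{k+1}-S_k$. Then $\Delta_kf=\psi_k*f$, where $\hat\psi\in C_c^\infty(\mathbb R^n\setminus\{0\})$.

If $f_0$ takes values in a compact convex set $K$, then
$$\operatorname{dist}(S_kf_0,K)\le\tfrac\varepsilon2\operatorname{diam}K.\tag{9}$$
Indeed, with $s=\int\varphi^-\le\varepsilon/2$, each value of $S_kf_0$ has the form $(1+s)y-sy'$ with $y,y'\in K$.

### 5.2 Averaging at the stopping scale

**Lemma 5.** *Let $\mathcal B$ be a homogeneous constant-coefficient differential operator of order $b\ge1$. Let $\Gamma$ be a matrix-valued Schwartz kernel with $\int\Gamma=0$. Let $f\in L^1_{\rm loc}(\mathbb R^n)$, let $K$ be nonempty, compact and convex, and put $d=\operatorname{dist}(f,K)$. Assume that $Md\le\lambda$ on a nonempty closed set $\Lambda$, and that*
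$$w_k:=2^{-kb}\,\Gamma_k*f\quad\text{satisfies}\quad\mathcal Bw_k=\Delta_kf\qquad(k\in\mathbb Z).\tag{10}$$
*Then there are smooth $\chi_k:\mathbb R^n\to[0,1]$, each vanishing near $\Lambda$, such that the sums in*
$$f^J=f-\mathcal B\sum_{k\le J}\chi_kw_k$$
*are locally finite, and $f^J$ converges in $L^1_{\rm loc}$ as $J\to\infty$ to a function $g$ with*
$$g=f\ \text{ on }\Lambda,\qquad\operatorname{dist}(g,K)\le\varepsilon\operatorname{diam}K+C\lambda\ \text{ a.e.}$$
*The constant $C$ depends only on $\mathcal B,\Gamma,\varphi,\varepsilon$. If $f$ and $\Lambda$ are periodic, so is $g$.*

*Proof.* Since $Md$ is finite somewhere, $\int_{B_R}|f|=O(R^n)$ as $R\to\infty$. So $f$ is tempered, all the convolutions converge, and $S_kf\to f$ in $L^1_{\rm loc}$ as $k\to\infty$.

*Cut-offs.* Let $\delta(x)=\operatorname{dist}(x,\Lambda)$ and $r_k=L2^{-k}$, where $L\ge1$ is chosen below. Obtain $\chi_k$ by mollifying $\mathbf 1_{\{\delta>r_k\}}$ at radius $r_k/4$. Then
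$$\chi_k=0\text{ on }\{\delta<\tfrac34r_k\},\qquad\chi_k=1\text{ on }\{\delta>\tfrac54r_k\},\qquad|\partial^\alpha\chi_k|\le C_\alpha r_k^{-|\alpha|}.$$
The sums are locally finite because $\delta$ is locally bounded.

For $x\notin\Lambda$, let $j=j(x)$ be the integer with $\frac34r_j\le\delta(x)<\frac32r_j$. Near $x$ we have $\chi_k=0$ for $k<j$ and $\chi_k=1$ for $k>j$. Set $g=f$ on $\Lambda$. At $x\notin\Lambda$, set
$$g=S_{j+1}f-\mathcal B(\chi_jw_j)=\chi_jS_jf+(1-\chi_j)S_{j+1}f-R_j,\tag{11}$$
where $R_j=\mathcal B(\chi_jw_j)-\chi_j\mathcal Bw_j$. The second equality uses (10).

*The uniform bound.* On $\Lambda$ we have $d\le Md\le\lambda$ a.e. Now fix $x\notin\Lambda$. Write $f=f_0+f_1$, where $f_0$ is the nearest-point projection of $f$ onto $K$, so that $|f_1|=d$. There is a point of $\Lambda$ within $3L2^{-j-1}$ of $x$. By (8) and (9),
$$\operatorname{dist}(S_kf(x),K)\le\tfrac\varepsilon2\operatorname{diam}K+C_L\lambda\qquad(k=j,j+1).$$
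Since $K$ is convex, the same bound holds for the convex combination in (11).

Each term of $R_j$ is a constant matrix applied to $\partial^\alpha\chi_j\,\partial^\gamma w_j$, with $|\alpha|\ge1$ and $|\alpha|+|\gamma|=b$. Also $\partial^\gamma w_j=2^{-j|\alpha|}(\partial^\gamma\Gamma)_j*f$. Hence
$$|R_j(x)|\le\frac{C_0}L\sum_{|\gamma|<b}|(\partial^\gamma\Gamma)_j*f(x)|\le\frac{C_1}L\operatorname{diam}K+C_L\lambda.$$
In the last step we subtracted a point of $K$ from $f_0$, which is allowed because the kernels have integral zero, and applied (8) to $f_1$. The constants $C_0$ and $C_1$ do not depend on $L$. Choosing $L=\max(1,2C_1/\varepsilon)$ proves the bound.

*Convergence.* On $\Lambda$ we have $f^J=f=g$. Where $j(x)>J$ we have $f^J=f$. Where $j(x)\le J$, telescoping gives
$$f^J=f-\mathcal B(\chi_jw_j)-\sum_{k=j+1}^J\Delta_kf=g+f-S_{J+1}f.$$
Therefore
$$|f^J-g|\le|f-S_{J+1}f|+|f-g|\,\mathbf 1_{\{0<\delta<3r_J/4\}}.$$
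Both terms tend to zero in $L^1_{\rm loc}$, the second by dominated convergence. The construction commutes with translations, so it preserves periodicity. ∎

### 5.3 Potentials

The following algebraic construction is essentially due to Raiţă [11]. Let $s$ be the rank of $A(\xi)$, and let $\mu_1,\dots,\mu_s$ be the nonzero eigenvalues of $H(\xi)=A(\xi)^*A(\xi)$, with multiplicity. Put
$$p(\xi)=\prod_{\nu=1}^s\mu_\nu,\qquad T(\xi)=\prod_{\nu=1}^s\big(\mu_\nu\mathrm{Id}-H(\xi)\big).$$
Up to sign, the elementary symmetric functions of the $\mu_\nu$ are coefficients of the characteristic polynomial of $H$. So $p$ and $T$ are polynomials, homogeneous of degree $2s\ell$.

For $\xi\ne0$, diagonalizing $H$ shows that $p>0$ and $T=pP$, where $P(\xi)$ is the orthogonal projection onto $\ker A(\xi)$. Thus the real differential operator $\mathcal T=T(-i\partial)$ satisfies $\mathcal A\mathcal T=0$.

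The pseudoinverse $A^\dagger=(H+P)^{-1}A^*$ is smooth away from $0$ and homogeneous of degree $-\ell$. It satisfies
$$A^\dagger A=\mathrm{Id}-P,\qquad AA^\dagger=\mathrm{Id}-P',$$
where $P'$ is the orthogonal projection onto $\ker A^*$. The same construction applied to $A^*$ gives a polynomial $T'=p'P'$ with $T'A=0$ and $p'>0$ away from $0$.

### 5.4 Conclusion

*Proof of Theorem D.* Let $\Omega$ be the open set $\{Md>2\lambda\}$, and let $\Lambda$ be its complement. Since $Md\le\lambda+M(d\mathbf 1_{\{d>\lambda\}})$, the weak-type inequality on $X$ gives
$$|\Omega|\le CI/\lambda.\tag{12}$$
The set $\Lambda$ can be empty only on the torus. In that case, let $g$ be any constant in $K$. Otherwise we apply Lemma 5, with $2\lambda$ in place of $\lambda$, as follows.

In case (i), take $\mathcal B=\mathcal T$ and $\hat\Gamma=(\hat\psi/p)\,\mathrm{Id}$. Away from $0$ we have $(\mathrm{Id}-P)\hat f=A^\dagger A\hat f=0$. Therefore
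$$\widehat{\mathcal Tw_k}=\hat\psi(2^{-k}\xi)P\hat f=\widehat{\Delta_kf},$$
which is (10). Since $\mathcal A\mathcal T=0$, we have $\mathcal Af^J=0$ for every $J$, and so $\mathcal Ag=0$.

In case (ii), take $\mathcal B=\mathcal A$ and $\hat\Gamma=i^{-\ell}\hat\psi A^\dagger$. This kernel is real because $A^\dagger(-\xi)=(-1)^\ell A^\dagger(\xi)$. From $f=\mathcal Au$ we get $T'(-i\partial)f=0$, so $P'\hat f=0$ away from $0$. Therefore
$$\widehat{\mathcal Aw_k}=\hat\psi(2^{-k}\xi)(\mathrm{Id}-P')\hat f=\widehat{\Delta_kf},$$
which is again (10). The growth bound on $f$ gives $\|w_k\|_{L^1(B_R)}\le C_{R,f}2^{-k\ell}$ for $k\ge0$. Hence
$$v=u-\sum_{k\in\mathbb Z}\chi_kw_k$$
converges in $L^1_{\rm loc}$. It satisfies $\mathcal Av=g$, and $v=u$ on $\Lambda$.

In every case (2) holds, and all changes take place in $\Omega$. So (12) gives the measure bounds. Finally, $|f-g|\le d+\operatorname{diam}K+\operatorname{dist}(g,K)$, whence
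$$\|f-g\|_1\le I+(C\lambda+2\operatorname{diam}K)\,|\Omega|.$$
Together with (12), this proves (3). ∎

*Proof of Corollary E.* Given $\eta>0$, choose first $\varepsilon$ and then $\lambda$ so that the right side of (2) is at most $\eta$. With these parameters fixed, the remaining bounds in Theorem D tend to zero as $j\to\infty$. Now let $\eta=\eta_j$ tend to zero sufficiently slowly. ∎

**Remark.** Theorem D with $K=\{0\}$ shows that every constant rank operator has Schiffer's property (ZL). For these operators, that hypothesis can therefore be dropped from his classification of the Young measures generated by uniformly bounded $\mathcal A$-free sequences [12, Theorem 1.2].
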